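\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Cav}{Cav}
\DeclareMathOperator{\Vex}{Vex}
\newcommand{\APS}{\mathrm{APS}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}

\title{Securing a Constant Fair Share with Polynomial Communication:\\ A Dynamic Posted-Price Game for Subadditive Agents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{titlepage}
\maketitle

\begin{abstract}
When $n$ agents divide $m$ indivisible goods, each would like a fair share: her maximin share (MMS) under equal entitlements, or her anyprice share (APS) in general. A subadditive valuation can take exponentially many bits to describe, and no agent can count on the others to cooperate. One therefore wants a short public game in which every agent can secure a constant fraction of her share on her own. The bidding game achieves this for additive and submodular agents, but provably fails for subadditive ones. For them, the best published guarantee is $\Omega(1/\log^* n)$ of the MMS, even with unlimited communication and full cooperation.

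We construct such a game. It is deterministic, it exchanges polynomially many bits, and its mediator runs in polynomial time. Whatever the other agents do, a subadditive agent can secure $1/111$ of her APS (and hence of her MMS) under equal entitlements, and $1/943$ of her APS under arbitrary entitlements. The mediator posts item prices computed from the standing bids and accepts a new bid whenever it lowers an explicit potential. Our main technical contribution is a damped fixed-point iteration that turns any subadditive valuation into a concave measure of exposure to prices. An inverse-polynomial damping parameter suffices, and this makes the prices stabilize after polynomially many moves. We do not bound the agents' own computation.
\end{abstract}
\end{titlepage}

\tableofcontents

\section{Introduction}

Cut-and-choose has two virtues besides being fair. The agents say very little, and each is protected by her own play, whatever the other one does. For indivisible goods, the usual benchmarks are the maximin share (MMS)~\cite{budish} and, when entitlements may differ, the anyprice share (APS)~\cite{bef}. It is natural to ask for a procedure that delivers a good fraction of these shares and keeps both virtues.

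The standard procedure is the \emph{bidding game} of Babaioff, Ezra, and Feige~\cite{bef}, in which agents spend budgets equal to their entitlements on the right to pick items. An additive agent has a strategy that secures $3/5$ of her APS against any opponents~\cite{bef}, and a submodular agent can secure $1/3$~\cite{buf}. The approach stops there. Feige and Grinberg~\cite{fg} show that a subadditive agent can secure $(1-o(1))\frac{\log\log m}{\log m}$ of her APS, and that no strategy does asymptotically better, even for XOS valuations and the MMS.

Another line of work asks only whether good allocations exist. For subadditive agents with equal entitlements, the guaranteed fraction of the MMS has risen from $\Omega(1/\log n)$~\cite{fh} to $\Omega(1/(\log\log n)^2)$~\cite{ss}, $\Omega(1/\log\log n)$~\cite{feige25}, and recently $\Omega(1/\log^* n)$~\cite{lisun}. Li and Sun~\cite{lisun} list a constant fraction as open. Existence is also weaker than what we want. An object can always exist, and be easy to verify, and still take exponential communication to find, as approximate Nash equilibria do~\cite{br}.

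In this paper, we show that a constant fraction of the APS can be \emph{secured} with polynomial communication. We give a deterministic game, run by a polynomial-time mediator, in which a subadditive agent obtains $1/111$ of her APS under equal entitlements (Theorem~\ref{thm:equal}) and $1/943$ of her APS under arbitrary entitlements (Theorem~\ref{thm:arbitrary}). The guarantee holds even if all other agents collude against her. When everyone plays safely, the game is a polynomial-communication protocol that finds an allocation meeting all the guarantees at once.

The design resembles the transaction fee mechanism of Ferreira, Moroz, Parkes, and Stern~\cite{fmps}. They recompute a posted price from the bids that a blockchain can observe, and they truncate the influence of large bids. They obtain convergence from a damped update of the form $\alpha f+(1-\alpha)\,\mathrm{id}$ together with concavity, and they read off a constant-factor guarantee at the fixed point. We follow them in using a damped update. Ours acts on a function of bids and prices instead of a single number, so none of their theorems applies directly.

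As is usual in communication complexity, agents may do unlimited private computation. The safe strategies we construct are not known to run in polynomial time, even with demand queries.

\subsection{Brief technical overview}

Each agent bids on the items of one bundle. The mediator posts to her a price for every item, namely the Euclidean norm of a reserve of $1$ and the other agents' bids. She holds the items on which she meets the price.

\vspace{1mm}\noindent\textbf{Why must bids be revised?} A subadditive agent can lose nearly all of her value by losing a tiny part of her bundle, and this can happen at many scales~\cite{dkl}. So she must be able to move her bids to where they are needed. We use \emph{splits}: random changes that preserve the mean of her squared bids. If everyone else's interests are concave in those squared bids, some outcome of the split does them no harm in total.

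\vspace{1mm}\noindent\textbf{Why is there always a good split?} Imagine three copies of the agent, each facing its own prices. Let each copy bid the geometric mean of the prices faced by the other two. Every item is then won by some copy, so by subadditivity one copy wins a third of the value. Moreover, a split of the prices in one copy is answered by a split of the squared bids in the other two. We convert this symmetry into a \emph{gauge}, a function that measures how far the agent is from being able to win and is concave in the prices (Theorem~\ref{thm:gauge}).

\vspace{1mm}\noindent\textbf{Why damp the update?} The symmetry alone gives no bound on the number of splits. We define the gauge as the fixed point of a damped update with convergence parameter $\alpha$. A losing agent whose gauge is small can then reduce it by $\Omega(\alpha)$ with one split. The main work is to show that the symmetry argument survives with $\alpha=\Theta(m^{-3})$ (Lemma~\ref{lem:mirror}).

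\vspace{1mm}\noindent\textbf{Why truncate?} An agent whose gauge is large starts over on a random bundle, at a higher bid level if needed. This hurts the others, so the potential carries a charge that pays for future restarts. The charge is quadratic in the prices until they reach her current level and linear afterwards. The quadratic part makes it drop when she restarts, and the truncation limits what her restart costs everyone else.

The mediator never learns a gauge. It sees only linear upper bounds that the agents declare, and it accepts any move that lowers the declared potential. This is why both the length of the game and the safety of an honest agent are independent of the others' behavior.

\subsection{Related work}

Table~\ref{tab} lists the closest results. No fraction above $1/2$ is possible, even for the MMS~\cite{ghsy}. Plaut and Roughgarden~\cite{pr} study the communication complexity of envy-freeness and proportionality for combinatorial valuations.

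\begin{table}[ht]
\centering
\begin{tabular}{llll}
\toprule
\textbf{Reference} & \textbf{Entitlements} & \textbf{Share} & \textbf{Fraction}\\
\midrule
Bidding game~\cite{fg} & arbitrary & APS & $(1-o(1))\log\log m/\log m$\\
Feige~\cite{feige25} & equal & MMS & $1/(8\log\log n)$\\
Li and Sun~\cite{lisun} & equal & MMS & $\Omega(1/\log^* n)$\\
Theorem~\ref{thm:equal} & equal & APS & $1/111$\\
Theorem~\ref{thm:arbitrary} & arbitrary & APS & $1/943$\\
\bottomrule
\end{tabular}
\caption{Guarantees for subadditive agents. The first row and the last two are secured by safe strategies in a game.}
\label{tab}
\end{table}

Several of our ingredients are borrowed. Letting copies of an agent cover a bundle between them is the idea behind Feige's rounding~\cite{feige09} and the mirror lemma of Correa and Cristi~\cite{cc}. Seddighin and Seddighin~\cite{ss} use several copies to lower an agent's failure probability. Alternating concave and convex envelopes, and comparing solutions by a maximum principle, go back to Mertens and Zamir~\cite{mz} and to splitting games~\cite{laraki,lr}. Restarting an unsatisfied agent on a cheap bundle to improve a truncated potential is the method of Ghodsi et al.~\cite{ghsy} for XOS agents, extended to the APS in~\cite{fg}. Our truncated charge is a Huber function~\cite{huber}, used much as in proofs of Doob's maximal inequality. The last phase of our game for arbitrary entitlements is Feige's token game~\cite{feige25}.

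\section{Model}

\subsection{Preliminaries}

There is a set $M$ of $m$ items and there are $n$ agents. Agent $i$ has a public \emph{entitlement} $b_i>0$, with $\sum_i b_i=1$. Entitlements are rationals of polynomial length. She also has a private \emph{valuation} $v_i:2^M\to\R_{\ge0}$, which is monotone, satisfies $v_i(\emptyset)=0$, and is \emph{subadditive}: $v_i(A\cup A')\le v_i(A)+v_i(A')$. An \emph{allocation} gives the agents disjoint sets of items.

\begin{definition}[Shares]
A distribution over bundles is \emph{$b$-spread} if every item lies in the random bundle with probability at most $b$. The \emph{anyprice share} $\APS_i$ is the largest $a$ for which some $b_i$-spread distribution is supported on bundles of value at least $a$. The \emph{maximin share} is the largest $a$ for which $M$ can be partitioned into $n$ bundles of value at least $a$.
\end{definition}

A uniformly random part of a partition is $1/n$-spread. So under equal entitlements the APS is at least the MMS, and we work with the APS throughout.

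For vectors, inequalities and products $x\circ y$ are coordinatewise, $\one$ is the all-ones vector, and $\one_S$ is the indicator of $S$. We write $|x|$ for the $\ell_1$ norm and $\|x\|$ for the Euclidean norm. A \emph{split} of a vector $x$ is a finite convex combination $x=\sum_k q_kx_k$.

\subsection{Allocation games}

\begin{definition}[Allocation game]
An \emph{allocation game} is a deterministic protocol run by a mediator who knows only $M$ and the entitlements. The mediator asks agents for public messages in prescribed formats, replaces any illegal message by a default, and finally outputs an allocation. A \emph{strategy} for agent $i$ chooses her messages from $v_i$ and the public history.
\end{definition}

We ask for the following two properties.
\begin{itemize}\itemsep0em
\item \textbf{Efficient.} Whatever the agents do, the total length of their messages and the running time of the mediator are polynomial in $n$ and $m$.
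\item \textbf{$\rho$-safe.} For every $v_i$, agent $i$ has a strategy that gives her value at least $\rho\cdot\APS_i$, whatever the other agents do.
\end{itemize}

\vspace{1mm}\noindent\textit{Remark.} In a $\rho$-safe game, every Nash equilibrium gives each agent expected value at least $\rho\cdot\APS_i$, since she could switch to her safe strategy.

\section{The Dynamic Posted-Price Game}\label{sec:game}

Both of our allocation games are built around one subgame. It has at most $n$ \emph{participants}. Participant $i$ has a public rational weight $\beta_i>0$, where $\sum_i\beta_i\le 1/28$. She also has a public family of \emph{permitted} bundles, which contains $\emptyset$ and can be tested in polynomial time. With $\beta:=\min_i\beta_i$, we fix
\[
\eta:=\frac1{1000m},\quad \alpha:=\frac{\eta^3}{4},\quad \delta:=\frac{\beta\alpha^2}{400},\quad \gamma:=\frac\delta5,\quad \Lambda:=\frac{50m}{\beta^2},\quad \zeta:=\frac{1}{\lceil 100mn\Lambda/\delta\rceil}.
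\]

\begin{definition}[Position]
A \emph{position} of participant $i$ is a tuple $(x_i,w_i,r_i,\lambda_i)$ with $x_i,w_i,r_i\in\R_{\ge0}^M$ and $\lambda_i\ge0$. It is \emph{legal} if all its entries are multiples of $\zeta$ in $[0,\Lambda]$ and the support of $x_i$ is a permitted bundle. Her \emph{bid} on item $j$ is $\sqrt{x_{ij}}$, and $\lambda_i$ is her \emph{level}.
\end{definition}

Informally, $w_i$ declares how prices affect her current bundle, and $r_i$ declares how they would affect a fresh one. No money changes hands.

\begin{definition}[Price update rule]
The \emph{posted price} of item $j$ for participant $i$ is
\[
z^i_j:=\Big(1+\sum_{i'\ne i}x_{i'j}\Big)^{1/2}.
\]
She \emph{holds} the set $A_i:=\{j:\sqrt{x_{ij}}\ge z^i_j\}$.
\end{definition}

If $j\in A_i$, then $x_{ij}>0$ and $x_{ij}>x_{i'j}$ for all $i'\neq i$. So the sets $A_i$ are disjoint, and $A_i$ lies in the support of $x_i$.

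\begin{definition}[Truncated charge]
For $\ell,\lambda\ge0$, let
\[
h(\ell,\lambda):=\inf_{\sigma>\lambda}\Big(\frac{9\ell^2}{4\sigma}+\sigma-\lambda\Big)=
\begin{cases}
3\ell-\lambda & \text{if }\lambda\le 3\ell/2,\\
9\ell^2/(4\lambda) & \text{if }\lambda> 3\ell/2.
\end{cases}
\]
\end{definition}

\begin{observation}\label{obs:h}
The function $h$ is nonnegative, $3$-Lipschitz in $\ell$, and $1$-Lipschitz in $\lambda$. It is a nondecreasing concave function of $\ell^2$. Moreover, $\lambda+h(\ell,\lambda)\ge3\ell$ and $h(\ell,9\ell/4)=\ell$.
\end{observation}
\begin{proof}
The infimum is over nondecreasing affine functions of $\ell^2$, and $9\ell^2/(4\sigma)+\sigma\ge3\ell$. The remaining statements follow from the closed form.
\end{proof}

\begin{definition}[Potential]
The \emph{burden} of participant $i$ and the \emph{potential} are
\[
F_i:=w_i\cdot z^i+3\,r_i\cdot z^i+h(r_i\cdot z^i,\lambda_i),\qquad
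\Psi:=\sum_i\Big(\beta_iF_i+\frac{\beta_i^2|x_i|}{200m}\Big).
\]
The \emph{score} is a multiple of $\gamma$ within distance $\gamma$ of $\Psi$, computed from the positions by a fixed rule.
\end{definition}

The last term of $\Psi$ only keeps the bids polynomially bounded. The score avoids exact arithmetic with square roots. It can be computed in polynomial time, because $\Psi$ is Lipschitz in the prices with a polynomially bounded constant.

\begin{definition}[Dynamic posted-price game]
The game proceeds as follows.
\begin{enumerate}[label=(\arabic*)]\itemsep0em
\item Each participant announces a legal position $(0,0,r_i,0)$ with $|r_i|\le1.01$. The default is $r_i=0$.
\item\label{step:round} In a \emph{round}, the mediator polls the participants in order. Each may propose a new position. It replaces her old one if it is legal and strictly lowers the score, and the prices are then updated.
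\item If some proposal was accepted in the round, return to step~\ref{step:round}. Otherwise the prices are at \emph{equilibrium}, and each participant $i$ receives $A_i$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:core}
Let $\theta>0$. Suppose participant $i$ has a $\beta_i$-spread distribution $\mu_i$ over permitted bundles of value at least $3\theta$. Then she has a strategy under which, whatever the others do, $v_i(A_i)\ge\theta$ at equilibrium and $A_i$ is contained in a bundle from the support of $\mu_i$.
\end{theorem}

We prove the theorem in Section~\ref{sec:stability}, after constructing the function that guides her declarations.

\section{Gauges via Fixed Point Theory}\label{sec:gauge}

In this section we fix a valuation $v$, a threshold $\theta>0$, and a bundle $S$ with $v(S)\ge3\theta$. Call $A\subseteq S$ \emph{acceptable} if $v(A)\ge\theta$. Acceptable sets are nonempty, and whenever three sets cover $S$, one of them is acceptable.

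Let $s:=|S|$. Squared bids range over $X:=(0,\infty)^S$ and prices over $Z:=[0,\infty)^S$. Let $\Delta:=\{z\in Z:|z|=1\}$. Define
\[
u(x,z):=\min_{A\text{ acceptable}}\ \max_{j\in A}\frac{z_j}{\sqrt{x_j}}.
\]
Thus $u(x,z)\le1$ exactly when the set $\{j:\sqrt{x_j}\ge z_j\}$ is acceptable. The function $u$ is nondecreasing and homogeneous in $z$, but it is far from concave. We replace it by a function that is.

\begin{definition}[Regular function]
A function $f:X\times Z\to\R_{\ge0}$ is \emph{regular} if:
\begin{enumerate}[label=(R\arabic*)]\itemsep0em
\item for each $x$, the function $f(x,\cdot)$ is the infimum of a nonempty family of linear functions with nonnegative coefficients;
\item $f$ is nonincreasing in $x$, and $f(cx,z)=f(x,z)/\sqrt c$ for all $c>0$.
\end{enumerate}
\end{definition}

By (R1), a regular function is concave, nondecreasing, homogeneous, and upper semicontinuous in $z$.

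\begin{definition}[Damped update]
Define
\begin{align*}
\Vex f(x,z)&:=\inf\Big\{\sum_kq_kf(x_k,z):\ x=\sum_kq_kx_k\text{ is a split in }X\Big\},\\
\Cav f(x,z)&:=\inf\big\{w\cdot z:\ w\ge0\text{ and }w\cdot z'\ge f(x,z')\text{ for all }z'\in Z\big\}.
\end{align*}
Starting from $K_0(x,z):=\sum_{j\in S}z_j/\sqrt{x_j}$, the \emph{damped update} is
\[
K_{t+1}:=\Cav\big(\alpha\,u+(1-\alpha)\Vex K_t\big).
\]
\end{definition}

\begin{lemma}\label{lem:fixed}
The functions $K_t$ decrease to a regular function $K$. The function $N:=\Vex K$ is regular and convex in $x$. Moreover:
\begin{enumerate}[label=(\roman*)]\itemsep0em
\item $K\ge\alpha u+(1-\alpha)N$.
\item For all $x\in X$ and $z\in\Delta$, there is a split $z=\sum_kq_kz_k$ in $\Delta$ with
\[
K(x,z)\le\sum_kq_k\big(\alpha\,u(x,z_k)+(1-\alpha)N(x,z_k)\big).
\]
\end{enumerate}
\end{lemma}

The iteration starts at $K_0(\one,\one)=s$. The next lemma shows that it comes all the way down to about $1$.

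\begin{lemma}\label{lem:mirror}
$N(\one,\one)\le1+2\eta s$.
\end{lemma}

We defer both proofs to Appendix~\ref{app:gauge}. For Lemma~\ref{lem:mirror}, we take the three copies from the overview and choose their prices to maximize the product of their values of $N$. The product of their values of $u$ is at most $1$, so it suffices to show $N\le u$ in each copy. We perturb the prices by a small strictly concave term. At the maximum, a split with variance $V$ then lowers the average of $N$ by a relative amount of order $\eta V$. It raises the average of $u$ by a relative amount of at most $V/\eta^2$. Since $u$ carries weight only $\alpha=\eta^3/4$, the first effect wins.

\begin{theorem}\label{thm:gauge}
The \emph{gauge} $g_S:=1.005\,K$ is regular and has the following properties.
\begin{enumerate}[label=(\roman*)]\itemsep0em
\item $g_S(\one,\one)\le1.009$, and $g_S(\one,z)\ge\alpha$ whenever $z\ge\one$.
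\item If $g_S(x,z)\le1$ and $u(x,z)>1$, there is a split $x=\sum_kq_kx_k$ in $X$ with
\[
\sum_kq_k\,g_S(x_k,z)\le g_S(x,z)-\frac{\alpha}{400}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
We have $u\le K_0$, the function $K_0$ is linear in $z$, and $N$ is concave in $z$. So Lemma~\ref{lem:fixed}(ii) and homogeneity give $K\le\alpha K_0+(1-\alpha)N$. By Lemma~\ref{lem:mirror}, $K(\one,\one)\le\alpha m+1.002\le1.003$. If $z\ge\one$, then $K(\one,z)\ge\alpha u(\one,z)\ge\alpha$. This proves (i).

For (ii), Lemma~\ref{lem:fixed}(i) rearranges to $(1-\alpha)(K-N)\ge\alpha(u-K)$. Multiplying by $1.005$ and evaluating at $(x,z)$ gives
\[
g_S-\Vex g_S\ge\alpha\,(1.005\,u-g_S)>\frac{\alpha}{200}.
\]
Any split that comes within $\alpha/400$ of the infimum defining $\Vex g_S$ will do.
\end{proof}

\section{Analysis of the Dynamic Posted-Price Game}\label{sec:stability}

\subsection{Stability}

\begin{proposition}\label{prop:stable}
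Whatever the participants do, $\Psi\le0.217$ at all times, and the game reaches equilibrium within $O(m^6/\beta)$ rounds. Every message has $O(m\log(2mn/\beta))$ bits.
\end{proposition}
\begin{proof}
At the start all prices equal $1$, so $F_i=6|r_i|\le6.06$. The initial potential $\Psi_0$ is therefore at most $6.06/28<0.2165$. The score never rises, so $\Psi\le\Psi_0+2\gamma\le0.217$. The score starts at most at $\Psi_0+\gamma$, never falls below $-\gamma$, and drops by at least $\gamma$ with each accepted proposal. Hence at most $\Psi_0/\gamma+2=O(m^6/\beta)$ proposals are accepted. A position consists of $3m+1$ numbers, each taking at most $\Lambda/\zeta+1$ values.
\end{proof}

\subsection{Guarantee at equilibrium}

Fix a participant $i$ as in Theorem~\ref{thm:core}. Each bundle $S$ in the support of $\mu_i$ has a gauge $g_S$, which we apply to vectors in $\R^M$ by restricting them to $S$. Her \emph{restart cost} at prices $z$ is
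\[
\ell_i(z):=\E_{S\sim\mu_i}\big[g_S(\one,z)\big].
\]
This is again an infimum of nonnegative linear functions of $z$.

\begin{definition}[Sound position]
A position $(x,w,r,\lambda)$ of participant $i$ is \emph{sound} if $r\cdot z\ge\ell_i(z)$ for all $z\ge0$, and one of the following holds.
\begin{itemize}\itemsep0em
\item It is \emph{idle}: $x=w=0$ and $\lambda=0$.
\item The support of $x$ is a bundle $S$ in the support of $\mu_i$, $\lambda\ge\alpha$, and $w\cdot z\ge\lambda\,g_S(x,z)$ for all $z\ge0$.
\end{itemize}
\end{definition}

Soundness depends only on her own position, so the other participants cannot destroy it.

\begin{lemma}\label{lem:move}
Suppose all positions are legal, $\Psi\le0.217$, the position of participant $i$ is sound, and $v_i(A_i)<\theta$. Then she has a legal, sound position that lowers $\Psi$ by at least $\delta/2$.
\end{lemma}

We defer the proof to Appendix~\ref{app:move}. If her gauge is at most $1$, she splits as in Theorem~\ref{thm:gauge}(ii), and concavity protects the others. Otherwise, write $\ell$ for her restart cost. Her burden is at least $6\ell$, and restarting on a random bundle at level $9\ell/4$ brings it down to $5\ell$ in expectation. This saves $\beta_i\ell$. Because $\mu_i$ is spread, the restart costs the others at most $\frac92\Psi\cdot\beta_i\ell$, which is less.

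\begin{proof}[Proof of Theorem~\ref{thm:core}]
By Theorem~\ref{thm:gauge}(i), $\ell_i(\one)\le1.009$. So $\ell_i$ has a nonnegative linear upper bound $r$ with $|r|\le1.009+\zeta$. Rounding its entries up to multiples of $\zeta$ keeps $|r|\le1.01$, and she opens with this sound position.

Whenever she is polled, she passes if $v_i(A_i)\ge\theta$. Otherwise she proposes the position given by Lemma~\ref{lem:move}, which applies by Proposition~\ref{prop:stable}. The proposal lowers $\Psi$ by $\delta/2>2\gamma$, so it lowers the score and is accepted. In the last round no position changes, so she must have passed. Hence $v_i(A_i)\ge\theta$. Finally, $A_i$ lies in the support of $x_i$, and her position is sound.
\end{proof}

\section{The Game for Equal Entitlements}\label{sec:equal}

Theorem~\ref{thm:core} needs distributions that are $28$ times more spread than those defining the APS. An agent can make up the difference by cutting her bundles into pieces, provided no single item is worth too much.

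\begin{lemma}\label{lem:pieces}
Let $\nu,\theta>0$. Suppose every item of $S$ has value less than $\theta$, and $v(S)\ge(D-1)(\nu+\theta)+\nu$. Then $S$ contains $D$ disjoint sets of value at least $\nu$.
\end{lemma}
\begin{proof}
Repeatedly remove an inclusion-minimal set of value at least $\nu$. By subadditivity, each such set has value less than $\nu+\theta$. After at most $D-1$ removals, what remains still has value at least $\nu$.
\end{proof}

\begin{definition}[Game for equal entitlements]
In turn, each agent may take one available item and leave. If $n'>0$ agents stay, they play the dynamic posted-price game with $\beta_i=1/(28n')$. The permitted bundles are the sets of items that were not taken.
\end{definition}

\begin{theorem}\label{thm:equal}
For subadditive agents with equal entitlements, this game is efficient and $\frac1{111}$-safe.
\end{theorem}
\begin{proof}
Efficiency follows from Proposition~\ref{prop:stable}, as $\beta\ge1/(28n)$. For safety, we may assume $\theta:=\APS_i/111>0$. If an item of value at least $\theta$ is available at her turn, agent $i$ takes it. Otherwise she stays, and every item that is not taken has value less than $\theta$ to her.

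A bundle from her APS distribution avoids the $n-n'$ taken items with probability at least $n'/n$. Conditioning on this event gives a $1/n'$-spread distribution. Since $111=27\cdot4+3$, Lemma~\ref{lem:pieces} cuts each of its bundles into $28$ disjoint pieces of value at least $3\theta$. A uniformly random piece of a random bundle is $\beta_i$-spread, so Theorem~\ref{thm:core} secures value $\theta$.
\end{proof}

\section{The Game for Arbitrary Entitlements}\label{sec:arbitrary}

With unequal entitlements, an agent cannot simply take an item and leave, since this may reduce the share of an agent with a larger entitlement~\cite{fg}. We let such an agent announce a list of items instead, and we postpone the choice of her item until the others have bid.

An agent with $b_i<1/m$ has $\APS_i=0$, because a distribution over nonempty bundles contains some item with probability at least $1/m$. The mediator drops these agents and orders the rest so that $b_1\ge b_2\ge\cdots$.

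\begin{definition}[Game for arbitrary entitlements]
The game has four phases.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Roles.} In order, each agent becomes a \emph{single} or (by default) a \emph{bundler}. At the turn of agent $i$, let $B_i$ be the total entitlement of the earlier bundlers, and let $P_i^-$ be the set of marked items. To become a single, she announces a list $L_i\subseteq M\setminus P_i^-$ with $|L_i|>B_i/(2b_i)$. Its first item $p_i$ is then marked and gets the \emph{toll} $\tau(p_i):=b_i$. Unmarked items have toll $0$, and tolls add up over sets.
\item \emph{Prices.} Let $B$ be the total entitlement of all bundlers. The bundlers, if any, play the dynamic posted-price game with $\beta_i=b_i/(28B)$. A bundle $S$ is permitted for $i$ if $\tau(S)\le b_i/4$. Let $W$ be the union of the resulting sets $A_i$.
\item \emph{Reservations.} The mediator goes through the singles in order, keeping a set $R$ of reserved items. If $p_i\notin W\cup R$, it reserves $p_i$ for $i$. Otherwise let $C:=L_i\setminus(R\cup\{p_i\})$. If $C$ has an item outside $W$, it reserves one such item for $i$. If not, it reserves a \emph{pair} of items from $C$.
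\item \emph{Pairs.} If both items of a pair belong to one bundler, she chooses which to keep. Every other pair is an edge between two bundlers, and these edges are settled by a token. While unpicked edges remain, the token holder picks one of her unpicked edges, keeps her item of that pair, and passes the token to the other endpoint. If she has no such edge, the mediator moves the token to a bundler who has one. The token starts at an arbitrary bundler.
\end{enumerate}
Each single receives her reserved item, or the item of her pair that was not kept. Each bundler receives the rest of her set $A_i$.
\end{definition}

\begin{lemma}\label{lem:reserve}
Whatever the agents do, $|C|\ge2$ every time phase~(3) forms the set $C$. Hence every single receives an item from her list.
\end{lemma}

\begin{lemma}[Feige~\cite{feige25}]\label{lem:token}
Let $E$ be the set of items of bundler $i$ that lie in edges. If each has value at most $\theta$ to her, she can play phase~(4) so as to keep a subset of $E$ of value at least $(v_i(E)-\theta)/2$, whatever the others do.
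\end{lemma}

We defer the proofs to Appendix~\ref{app:arbitrary}.

\begin{theorem}\label{thm:arbitrary}
For subadditive agents with arbitrary entitlements, this game is efficient and $\frac1{943}$-safe.
\end{theorem}
\begin{proof}
Phase~(2) is efficient by Proposition~\ref{prop:stable}, as $\beta\ge1/(28m)$. The other phases are clearly efficient.

For safety, assume $\theta:=\APS_i/943>0$, and call an item \emph{large} if its value to agent $i$ is at least $\theta$. If more than $B_i/(2b_i)$ large items lie outside $P_i^-$, she lists them and receives one by Lemma~\ref{lem:reserve}. Otherwise she becomes a bundler.

Let $S$ be drawn from her APS distribution. It contains a large item outside $P_i^-$ with probability at most $B_i/2\le B/2$. The total toll is at most $1-B$, so $\E[\tau(S)]\le b_i(1-B)$. By Markov's inequality, $\tau(S)\ge b_i$ with probability at most $1-B$. Thus neither event occurs with probability at least $B/2$. In that case $S$ has no large item at all, because every item of $P_i^-$ has toll at least $b_i$. Conditioning on this case gives a $2b_i/B$-spread distribution.

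Since $943=58\cdot16+15$, Lemma~\ref{lem:pieces} cuts each of its bundles into $59$ disjoint pieces of value at least $15\theta$. At most three pieces have toll above $b_i/4$. Choosing uniformly among $56$ of the others gives a $\beta_i$-spread distribution over permitted bundles. By Theorem~\ref{thm:core} with threshold $5\theta$, she ends phase~(2) with a set $A_i$ that has value at least $5\theta$ and no large item.

Partition $A_i$ into three parts. Let $E$ be her items that lie in edges. Let $A'$ contain one item from each pair inside $A_i$, and let $A''$ be the rest. She can keep all of $A'$, or all of $A''$, so she is done if either has value at least $\theta$. Otherwise $v_i(E)>3\theta$, and Lemma~\ref{lem:token} secures value more than $\theta$.
\end{proof}

\section{Conclusion}

The bidding game lets additive and submodular agents protect their own shares with little communication, but it cannot do so for subadditive agents. We have shown that a different game can. Its prices are recomputed from the standing bids, they reach equilibrium after polynomially many moves regardless of how agents behave, and at equilibrium every agent who plays safely holds a constant fraction of her anyprice share.

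\subsection{Future work}

The main question left open is computational. The mediator is efficient, but an agent must evaluate her gauge, and we do not know how to do this with polynomially many demand queries.

Our constants are far from the upper bound of $1/2$, and we do not know whether safety and polynomial communication force any loss beyond what existence already requires. It would also be interesting to reduce the number of rounds to a polylogarithm by letting agents move simultaneously.

\begin{thebibliography}{99}\itemsep0em
\bibitem{bef} M.~Babaioff, T.~Ezra, and U.~Feige. Fair-share allocations for agents with arbitrary entitlements. \emph{Mathematics of Operations Research}, 2024.
\bibitem{br} Y.~Babichenko and A.~Rubinstein. Communication complexity of approximate Nash equilibria. In \emph{STOC}, 2017.
\bibitem{buf} G.~Ben Uziahu and U.~Feige. On fair allocation of indivisible goods to submodular agents. Preprint, 2023.
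\bibitem{budish} E.~Budish. The combinatorial assignment problem: Approximate competitive equilibrium from equal incomes. \emph{Journal of Political Economy}, 2011.
\bibitem{cc} J.~Correa and A.~Cristi. A constant factor prophet inequality for online combinatorial auctions. In \emph{STOC}, 2023.
\bibitem{dkl} P.~D\"utting, T.~Kesselheim, and B.~Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. In \emph{FOCS}, 2020.
\bibitem{feige09} U.~Feige. On maximizing welfare when utility functions are subadditive. \emph{SIAM Journal on Computing}, 2009.
\bibitem{feige25} U.~Feige. From multi-allocations to allocations, with subadditive valuations. arXiv:2506.21493, 2025.
\bibitem{fg} U.~Feige and V.~Grinberg. Fair allocations with subadditive and XOS valuations. arXiv:2503.10513, 2025.
\bibitem{fh} U.~Feige and S.~Huang. Concentration and maximin fair allocations for subadditive valuations. arXiv:2502.13541, 2025.
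\bibitem{fmps} M.~V.~X. Ferreira, D.~J. Moroz, D.~C. Parkes, and M.~Stern. Dynamic posted-price mechanisms for the blockchain transaction fee market. arXiv:2103.14144, 2021.
\bibitem{ghsy} M.~Ghodsi, M.~Hajiaghayi, M.~Seddighin, S.~Seddighin, and H.~Yami. Fair allocation of indivisible goods: Beyond additive valuations. \emph{Artificial Intelligence}, 2022.
\bibitem{huber} P.~J. Huber. Robust estimation of a location parameter. \emph{Annals of Mathematical Statistics}, 1964.
\bibitem{laraki} R.~Laraki. The splitting game and applications. \emph{International Journal of Game Theory}, 2001.
\bibitem{lr} R.~Laraki and J.~Renault. Acyclic gambling games. arXiv:1702.06866, 2017.
\bibitem{lisun} B.~Li and A.~Sun. Toward constant-factor maximin share guarantees for subadditive valuations. arXiv:2611.05073, 2026.
\bibitem{mz} J.-F. Mertens and S.~Zamir. The value of two-person zero-sum repeated games with lack of information on both sides. \emph{International Journal of Game Theory}, 1971.
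\bibitem{pr} B.~Plaut and T.~Roughgarden. Communication complexity of discrete fair division. \emph{SIAM Journal on Computing}, 2020.
\bibitem{ss} M.~Seddighin and S.~Seddighin. Beating the logarithmic barrier for the subadditive maximin share problem. arXiv:2506.05613, 2025.
\end{thebibliography}

\newpage
\appendix

\section{Omitted Proofs from Section~\ref{sec:gauge}}\label{app:gauge}

\begin{proof}[Proof of Lemma~\ref{lem:fixed}]
We first record two facts about the envelopes.

\begin{claim}\label{cl:vex}
If $f$ is regular, then $\Vex f$ is regular, convex in $x$, and at most $f$.
\end{claim}
\begin{proof}
The trivial split gives $\Vex f\le f$. A convex combination of infima of nonnegative linear functions is again such an infimum, and so is the infimum over all splits. This gives (R1).

For any $x,x'\in X$, multiplying coordinatewise by $x'/x$ maps the splits of $x$ bijectively to those of $x'$. Taking $x'\ge x$ or $x'=cx$ gives (R2). Finally, splits of two points combine into a split of any convex combination of them, which gives convexity.
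\end{proof}

\begin{claim}\label{cl:cav}
Fix $x$. Suppose $f(x,\cdot)$ is nonnegative, homogeneous, and upper semicontinuous. Then every $z\in\Delta$ has a split in $\Delta$ with $s+1$ terms such that $\Cav f(x,z)\le\sum_kq_kf(x,z_k)$.
\end{claim}
\begin{proof}
The set $\{(z',y):z'\in\Delta,\ 0\le y\le f(x,z')\}$ is compact, and so is its convex hull $H$. Let $y^*$ be the largest $y$ with $(z,y)\in H$. By Carath\'eodory's theorem, $y^*\le\sum_kq_kf(x,z_k)$ for some split of $z$ with $s+1$ terms.

For $y>y^*$, strictly separate $(z,y)$ from $H$. Since $(z,0)\in H$, this yields an affine function on $\Delta$ that is at least $f(x,\cdot)$ and is less than $y$ at $z$. An affine function on $\Delta$ has the form $w\cdot z'$. Here $w\ge0$ because $f\ge0$, and $w\cdot z'\ge f(x,z')$ on all of $Z$ by homogeneity. Thus $\Cav f(x,z)\le y^*$.
\end{proof}

Let $f_t:=\alpha u+(1-\alpha)\Vex K_t$. The function $K_0$ is regular. Suppose $K_t$ is regular and $K_t\le K_0$. Then $f_t$ satisfies (R2), and $f_t\le K_0$ because $u\le K_0$. Since $K_0$ is linear in $z$, the function $K_{t+1}=\Cav f_t$ is regular and at most $K_0$.

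In particular $K_1\le K_0$. The update is monotone, so the sequence $K_t$ decreases, and its limit $K$ is regular. By Claim~\ref{cl:vex}, $N$ is regular and convex in $x$. Exchanging the infimum over $t$ with the infimum over splits shows that $\Vex K_t$ decreases to $N$. Hence $f_t$ decreases to $\alpha u+(1-\alpha)N$. Letting $t\to\infty$ in $K_{t+1}\ge f_t$ proves (i).

For (ii), note that each $f_t(x,\cdot)$ is bounded and upper semicontinuous on $\Delta$. Claim~\ref{cl:cav} gives splits $(q^t_k,z^t_k)_{k\le s+1}$ of $z$ such that, for all $t\ge t_0$,
\[
K(x,z)\le K_{t+1}(x,z)\le\sum_kq^t_kf_t(x,z^t_k)\le\sum_kq^t_kf_{t_0}(x,z^t_k).
\]
Pass to a subsequence along which these splits converge to a split $(q_k,z_k)$ of $z$. Upper semicontinuity gives $K(x,z)\le\sum_kq_kf_{t_0}(x,z_k)$ for every $t_0$. Letting $t_0\to\infty$ proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mirror}]
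For $z\in\Delta$, define the perturbed prices
\[
\hat z:=z+\eta\,(2-\|z\|^2)\,\one.
\]
Then $z_j+\eta\le\hat z_j\le z_j+2\eta\le2$ for all $j$. For a triple $(z^1,z^2,z^3)\in\Delta^3$, let
\[
x^1:=\hat z^2\circ\hat z^3,\quad x^2:=\hat z^1\circ\hat z^3,\quad x^3:=\hat z^1\circ\hat z^2,\qquad
P:=\prod_{a=1}^3N(x^a,z^a).
\]

\begin{claim}\label{cl:product}
For every triple, $\prod_a u(x^a,\hat z^a)\le1$.
\end{claim}
\begin{proof}
Otherwise, pick numbers $0<c_a<u(x^a,\hat z^a)$ with $c_1c_2c_3=1$. None of the three sets $\{j:\hat z^a_j/\sqrt{x^a_j}\le c_a\}$ is acceptable, so some item $j\in S$ lies in none of them. Then $\prod_a\hat z^a_j/\sqrt{x^a_j}>1$. But this product equals $1$ by the definition of the $x^a$.
\end{proof}

The function $N$ is jointly upper semicontinuous. Indeed, if $x'\ge(1-\epsilon)x$, then $N(x',z')\le N(x,z')/\sqrt{1-\epsilon}$ by (R2), and $N(x,\cdot)$ is upper semicontinuous. Hence $P$ attains a maximum on $\Delta^3$. We will show that this maximum is at most $1$, so we may assume it is positive.

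\begin{claim}\label{cl:max}
At a maximizer of $P$, we have $N(x^a,z^a)\le u(x^a,\hat z^a)$ for each $a$.
\end{claim}
\begin{proof}
By symmetry take $a=1$, and write $z=z^1$ and $x=x^1$. Note that $x$ does not depend on $z^1$.

For $a\in\{2,3\}$, the function $N(\cdot,z^a)$ is positive at $x^a$, and hence on all of $X$ by (R2). The function $N(\cdot,z^a)^{-2}$ is nondecreasing and homogeneous of degree one. The set on which it is at least $1$ is convex, because $N$ is convex in its first argument. Therefore $N(\cdot,z^a)^{-2}$ is concave. For $\xi\in X$, define
\[
G(\xi):=\frac{1}{N(\xi\circ\hat z^3,z^2)\;N(\xi\circ\hat z^2,z^3)}.
\]
This is a geometric mean of two positive, nondecreasing, concave functions that are homogeneous of degree one. So $G$ has the same properties. Maximality of $P$ says that
\begin{equation}\label{eq:max}
N(x,z')\le N(x,z)\,\frac{G(\hat z')}{G(\hat z)}\qquad\text{for all }z'\in\Delta.
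\end{equation}

Take the split $z=\sum_kq_kz_k$ from Lemma~\ref{lem:fixed}(ii). Let $d_k:=\|z_k-z\|$ and
\[
V:=\sum_kq_kd_k^2=\sum_kq_k\|z_k\|^2-\|z\|^2\le1.
\]
Since $\hat z\le2\cdot\one$, we have $\sum_kq_k\hat z_k=\hat z-\eta V\one\le(1-\eta V/2)\,\hat z$. By \eqref{eq:max} and the properties of $G$,
\begin{equation}\label{eq:N}
\sum_kq_kN(x,z_k)\le\Big(1-\frac{\eta V}2\Big)N(x,z).
\end{equation}
Next, $z_k\le z+d_k\one\le\max\{1,d_k/\eta\}\,(z+\eta\one)\le(1+d_k^2/\eta^2)\,\hat z$. As $u$ is nondecreasing and homogeneous in the prices,
\begin{equation}\label{eq:u}
\sum_kq_ku(x,z_k)\le\Big(1+\frac V{\eta^2}\Big)u(x,\hat z).
\end{equation}
Substitute \eqref{eq:N} and \eqref{eq:u} into Lemma~\ref{lem:fixed}(ii), and use $N\le K$. This gives
\[
\Big(\alpha+(1-\alpha)\frac{\eta V}2\Big)N(x,z)\le\Big(\alpha+\frac{\alpha V}{\eta^2}\Big)u(x,\hat z).
\]
Finally, $(1-\alpha)\eta/2\ge\eta/4=\alpha/\eta^2$. So the coefficient on the left is at least the one on the right, and $N(x,z)\le u(x,\hat z)$.
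\end{proof}

By Claims~\ref{cl:product} and~\ref{cl:max}, $P\le1$ on all of $\Delta^3$. Take $z^1=z^2=z^3=\one/s$. Then $\hat z^a=c\one$ for some $c\le1/s+2\eta$, and $x^a=c^2\one$. Each factor of $P$ equals $N(\one,\one)/(sc)$. Therefore $N(\one,\one)\le sc\le1+2\eta s$.
\end{proof}

\section{Omitted Proofs from Section~\ref{sec:stability}}\label{app:move}

\begin{proof}[Proof of Lemma~\ref{lem:move}]
Let $(x,w,r,\lambda)$ be the position of participant $i$, and let $S$ be the support of $x$. Write $z:=z^i$ and $\ell:=\ell_i(z)$. The vector $z$ does not depend on her position, and $\ell\ge\alpha$ by Theorem~\ref{thm:gauge}(i). By soundness and the monotonicity of $h$,
\begin{equation}\label{eq:own}
F_i\ge\lambda\,g_S(x,z)+3\ell+h(\ell,\lambda),
\end{equation}
where the first term is read as $0$ if she is idle.

\begin{claim}\label{cl:others}
Fix any position of a participant $i'\ne i$.
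\begin{enumerate}[label=(\alph*)]\itemsep0em
\item $F_{i'}$ is a concave function of $x_i$.
\item If her prices rise by at most a vector $d\ge0$, then $F_{i'}$ rises by at most $(w_{i'}+6r_{i'})\cdot d$.
\item $|w_{i'}+6r_{i'}|\le2F_{i'}$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $y_j:=(z^{i'}_j)^2$, which is affine in $x_i$. The terms $w_{i'}\cdot z^{i'}$ and $r_{i'}\cdot z^{i'}$ are concave in $y$. So is $(r_{i'}\cdot z^{i'})^2=\sum_{j,j'}r_{i'j}r_{i'j'}\sqrt{y_jy_{j'}}$. Part (a) follows because $h$ is a nondecreasing concave function of the square of its first argument. Part (b) holds because $h$ is nondecreasing and $3$-Lipschitz in that argument. Part (c) holds because $z^{i'}\ge\one$ and $h\ge0$.
\end{proof}

A \emph{candidate} is a pair $(x',\lambda')$ of a vector and a level, where the support of $x'$ is a bundle $S'$ in the support of $\mu_i$. Its entries need not be multiples of $\zeta$. Let $\Psi^*$ be the potential obtained by replacing $x_i$ with $x'$ and $F_i$ with
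\[
F^*:=\lambda'\,g_{S'}(x',z)+3\ell+h(\ell,\lambda').
\]

\begin{claim}\label{cl:candidate}
Some candidate satisfies $\Psi^*\le\Psi-\delta$. Its level is either $\lambda$ (and she is not idle) or $9\ell/4$.
\end{claim}
\begin{proof}
In each of two cases we give a random candidate with $\E[\Psi^*]\le\Psi-\delta$.

\vspace{1mm}\noindent\textbf{Case 1.} Suppose she is not idle and $g_S(x,z)\le1$. Since $v_i(A_i)<\theta$, we have $u(x,z)>1$. Draw $x'$ from the split in Theorem~\ref{thm:gauge}(ii), and keep $\lambda'=\lambda\ge\alpha$. By \eqref{eq:own}, $\E[F^*]\le F_i-\alpha^2/400$. Because $\E[x']=x$, we have $\E|x'|=|x|$, and by Claim~\ref{cl:others}(a) no other burden rises in expectation. Hence $\E[\Psi^*]\le\Psi-\beta_i\alpha^2/400\le\Psi-\delta$.

\vspace{1mm}\noindent\textbf{Case 2.} Otherwise, the first term of \eqref{eq:own} is at least $\lambda$. By Observation~\ref{obs:h}, $F_i\ge6\ell$. In particular, $\beta_i\ell\le0.217/6<0.04$. Draw $S'\sim\mu_i$, and set $\lambda':=9\ell/4$ and $x':=\lambda'^2\one_{S'}$. By (R2), $\lambda'g_{S'}(x',z)=g_{S'}(\one,z)$, whose expectation is $\ell$. Therefore
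\[
\E[F^*]=\ell+3\ell+\ell=5\ell\le F_i-\ell.
\]
The prices of every other participant rise by at most $\lambda'\one_{S'}$, and $\E[\one_{S'}]\le\beta_i\one$. By Claim~\ref{cl:others}(b) and~(c), the weighted sum of their burdens rises in expectation by at most
\[
2\lambda'\beta_i\sum_{i'\ne i}\beta_{i'}F_{i'}\le\frac92\,\Psi\,\beta_i\ell\le0.9765\,\beta_i\ell.
\]
The last term of the potential rises by at most $\beta_i^2\lambda'^2/200\le0.002\,\beta_i\ell$. Adding up, $\E[\Psi^*]\le\Psi-0.02\,\beta_i\ell\le\Psi-\delta$.
\end{proof}

It remains to turn this candidate into a legal position. By (R1), there are nonnegative linear upper bounds $w'$ for $\lambda'g_{S'}(x',\cdot)$ and $r'$ for $\ell_i(\cdot)$ that exceed these functions at $z$ by at most $\zeta$. Round the entries of $x'$, $w'$, and $r'$ up to multiples of $\zeta$, and round $\lambda'$ down. The support of $x'$ is unchanged. The level is still at least $\alpha$, since it is either the old level or at least $9\alpha/4-\zeta$. As $g_{S'}$ is nonincreasing in its first argument, the rounded position is sound.

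We compare its potential with $\Psi^*$.
\begin{itemize}\itemsep0em
\item Each of $w'\cdot z$ and $r'\cdot z$ exceeds its ideal value by at most $\zeta(1+|z|)$. By Observation~\ref{obs:h}, her burden is at most $F^*+7\zeta(1+|z|)+\zeta$.
\item Rounding $x'$ raises each price of the others by at most $\zeta/2$. By Claim~\ref{cl:others}(b) and~(c), this adds at most $\zeta\Psi^*\le\zeta$.
\item The last term of the potential rises by at most $\zeta$.
\end{itemize}
The other positions are legal, so $1\le|z|\le m\sqrt{1+n\Lambda}\le mn\Lambda$. The total error is thus at most $17\zeta|z|\le\delta/2$, and the new potential is at most $\Psi-\delta/2$.

Finally, the new potential is below $0.217$ and all prices are at least $1$. This forces every entry of $w'$ and $r'$ to be at most $1/\beta$, and every entry of $x'$ to be at most $0.217\cdot200m/\beta^2\le\Lambda$. The level is either the old one or at most $9\ell/4\le1/\beta$. The bundle $S'$ is permitted. So the position is legal.
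\end{proof}

\section{Omitted Proofs from Section~\ref{sec:arbitrary}}\label{app:arbitrary}

\begin{proof}[Proof of Lemma~\ref{lem:reserve}]
For a single $i$, let $P_i:=P_i^-\cup\{p_i\}$ and $k_i:=|W\cap P_i|$. Every item of $P_i$ has toll at least $b_i$. The set of a bundler who comes after $i$ has toll at most $b_i/4$, so it contains no such item. The sets of the bundlers before $i$ have total toll at most $B_i/4$. Hence $k_i\le B_i/(4b_i)$, and so $|L_i|>2k_i$. It follows that $L_i\setminus\{p_i\}$ has at least $2k_i$ items, none of which is in $P_i$.

Give each item of $W$ weight $1$ and every other item weight $2$. We show by induction that after single $i$ is processed, the weight of $R\setminus P_i$ is at most $2k_i$. Before she is processed, the weight of $R\setminus P_i^-$ is at most $2|W\cap P_i^-|$.

If $p_i\notin W\cup R$, the mediator reserves $p_i\in P_i$, and neither side of the inequality changes. Otherwise there are two possibilities. If $p_i\in W$, then $k_i=|W\cap P_i^-|+1$. If $p_i\in R\setminus W$, then marking $p_i$ removes weight $2$ from $R\setminus P_i^-$. Either way, $R\setminus P_i$ has weight at most $2k_i-2$ before her reservation, and therefore has at most $2k_i-2$ items. So $|C|\ge2$. Her reservation adds weight exactly $2$, which completes the induction.

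Reservations are disjoint. A reserved item that is not in a pair lies outside $W$, and exactly one item of each pair is kept by a bundler. So each single receives an item from her list, and no one else receives it.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:token}]
We recall Feige's argument, to make clear that it needs no cooperation. In the \emph{picking game} for a monotone set function $f$ on a finite set $E$, an agent and an opponent alternately pick elements. The agent receives $f$ of her picks, and the opponent tries to minimize this. We use two results from~\cite[Section~2.1]{feige25}.
\begin{enumerate}[label=(\alph*)]\itemsep0em
\item For every monotone $f$, the value the agent can guarantee when moving first is at least the value she can guarantee when moving second.
\item If $f$ is a subadditive valuation and every element has value at most $\theta$, she can guarantee $(f(E)-\theta)/2$ when moving second.
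\end{enumerate}

Identify the edges of bundler $i$ with her items in $E$. At any moment, consider the picking game on her unpicked edges with payoff $v_i(Y\cup\cdot)$, where $Y$ is the set of items of $E$ that she has kept so far. Let her \emph{standing} be the value of this game, with her moving first if she holds the token and second otherwise. By (a) and (b), her standing starts at $(v_i(E)-\theta)/2$ or more.

Her standing never falls. When she picks optimally, the token leaves her and her standing is unchanged. When another bundler picks one of her edges, this is a move of the opponent, and the token comes to her. When the mediator moves the token to her, (a) applies. The mediator takes the token from her only when she has no edges left, and picks of other edges do not affect her. At the end, her standing equals $v_i(Y)$.
\end{proof}

\end{document}
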